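# Algebraic points of given degree on compactifications of vector groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We count algebraic points of fixed degree and bounded height on all equivariant compactifications of vector groups of large index, and deduce the Batyrev–Manin conjecture for their symmetric powers.

**Contents.** Introduction · 1. Geometry · 2. Heights, logarithmic forms · 3. The affine line · 4. A uniform bound · 5. Summation over fields · References

## Introduction

Fix a number field $F$, a smooth projective variety $X$ over $F$, and an adelically metrized line bundle $L$ on $X$. For a finite extension $K/F$, let $H_K$ be the associated height on $X(K)$, normalized so that $H_K=H_F^{[K:F]}$ on $X(F)$. Given $d\ge2$ and an open subset $U\subset X$, one would like to know the growth of
$$N_d(U,L,B)=\#\{x\in U(\bar F)\ ;\ [F(x):F]=d,\ H_{F(x)}(x)\le B\}.$$
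The conjugates of such a point form a rational point, of the same height, on $\operatorname{Sym}^dX$. The question thus belongs to the conjecture of Batyrev and Manin [3], in the form which allows a thin exceptional set (see [14]).

Nearly all known answers concern $\mathbf P^n$. Over $\mathbf Q$, they are due to Schmidt [20] for $d=2$ and to Gao [10] for $n>d$. Over any number field, Masser and Vaaler [17] treated $n=1$, and Widmer [24] treated $n>5d/2+4+2/(d[F:\mathbf Q])$; see also Guignard [11]. Quadratic points on certain quadric surfaces were counted by Le Rudulier [16] and by Balestrieri, Destagnol, Lyczak, Park and Rome [2].

The natural method is to count over each field $K$ and then to sum over $K$. As explained in [2], the existing proofs of Manin's conjecture do not allow this. Their dependence on $K$ is unspecified, and they do not isolate the points which generate $K$.

We overcome both difficulties for smooth projective equivariant compactifications $X$ of $G=\mathbf G_a^n$ of large index. Let $L$ be big. Using the adelic Poisson formula, Chambert-Loir and Tschinkel [6] proved that for each fixed $K$,
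$$\#\{x\in G(K)\ ;\ H_K(x)\le B\}\sim c(K)\,B^a(\log B)^{b(K)-1},$$
where $c(K)>0$ and $a$, $b(K)$ are the Batyrev–Manin invariants of $(X_K,L)$.

Say that $(X,L)$ *has index at least* $\kappa$ if $aL-\kappa A$ lies in the effective cone for some divisor $A$ whose complete linear system defines a generically finite map. For instance, if $\omega_X^{-1}=\mathcal O(\kappa A)$ with $A$ very ample, this holds for every big $L$. For each $\kappa$ there are such varieties with moduli and with arbitrarily large Picard rank (Examples 1.6). Let $\mathcal K$ be the set of extensions $K\subset\bar F$ of degree $d$ over $F$.

**Theorem 1.** *Suppose that $(X,L)$ has index at least $\kappa>2d+3$, and put $b_d=\max_{K\in\mathcal K}b(K)$. Then, as $B\to\infty$,*
$$N_d(G,L,B)\sim\Big(\sum_{K\in\mathcal K,\ b(K)=b_d}c(K)\Big)B^a(\log B)^{b_d-1},$$
*and the series converges.*

No exceptional set is removed here. The bound on $\kappa$ is optimal up to a factor of about $2$, since the conclusion fails for $\mathbf P^{d-1}$, which has index $d$. A much smaller index suffices once a thin set is discarded.

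**Theorem 2.** *There is an absolute constant $C_0$ with the following property. Suppose that $(X,L)$ has index at least $\kappa$, where*
$$\kappa>\min\big(d+3,\ C_0\log^3(d[F:\mathbf Q])\big).$$
*Then $Y=\operatorname{Sym}^dX$, with the height induced by $L$, satisfies the Batyrev–Manin conjecture. That is, its invariants are $a$ and $b(F)$, and there are a thin set $Z\subset Y(F)$ and a constant $c>0$ such that*
$$\#\{z\in Y(F)\setminus Z\ ;\ H(z)\le B\}\sim c\,B^a(\log B)^{b(F)-1}.$$

Both results follow by dominated convergence from Theorem 4.5, an upper bound which has the exact order of magnitude in $B$ and decays with $K$. To prove it, we choose the coordinates of a point one at a time. At every place, each coordinate is confined to a bounded number of discs whose centres depend only on the earlier coordinates. An inequality for logarithmic forms bounds the product of the radii, and the invariance of local heights under bounded translations lets us take all the radii at least $1$. Each coordinate then ranges over a fractional ideal, and geometry of numbers gives a saving.

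## 1. Geometry

### 1.1. The boundary

Let $D=X\setminus G$, and let $D_\alpha$ be its irreducible components over $F$. Write $F_\alpha$ for the algebraic closure of $F$ in $F(D_\alpha)$. Let $x_1,\dots,x_n$ be linear coordinates on $G$ and put $dx=dx_1\wedge\dots\wedge dx_n$.

**Proposition 1.2** ([12]; [6], §§1–2). *The $D_\alpha$ are $G$-stable divisors. They form a basis of $\operatorname{Pic}(X)$ and generate the effective cone. One has $\operatorname{div}(dx)=-\sum\rho_\alpha D_\alpha$ with $\rho_\alpha\ge2$.*

Write $L\sim\sum\lambda_\alpha D_\alpha$, so that all $\lambda_\alpha>0$. Then $a=\max\rho_\alpha/\lambda_\alpha$. Moreover, $b(K)$ is the total number of field factors of the algebras $K\otimes_FF_\alpha$ for which $\rho_\alpha=a\lambda_\alpha$.

**Theorem 1.3** ([6], Theorem 0.1). *For every finite extension $K/F$ there is $c(K)>0$ such that the number of $x\in G(K)$ with $H_K(x)\le B$ is asymptotic to $c(K)B^a(\log B)^{b(K)-1}$.*

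In [6] the metrics are smooth. The statement extends to continuous adelic metrics by uniform approximation at finitely many places.

We may replace $X$ by an equivariant log resolution of $(X,D)$, and $L$, $A$ by their pull-backs. This changes neither the counting functions nor, consequently, $a$, $b(K)$ and $c(K)$. The hypothesis on the index is preserved. So we assume in the proofs that the $D_\alpha$ are smooth and meet transversally.

### 1.4. Triangular coordinates

Fix $A$ and $\kappa\ge1$ as in the definition of the index. We may take $A=\sum\nu_\alpha D_\alpha$ with integers $\nu_\alpha\ge 0$. The hypothesis then reads
$$a\lambda_\alpha\ge\kappa\nu_\alpha\quad\text{for all }\alpha .$$

**Lemma 1.5.** *After a linear change of coordinates, there are polynomials*
$$y_j=x_j+p_j(x_1,\dots,x_{j-1})\qquad(1\le j\le n)$$
*over $F$ whose poles are bounded by $A$. Moreover, $\nu_\alpha\ge1$ for all $\alpha$, and $\kappa\le n+1$.*

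*Proof.* The space $V=H^0(X,\mathcal O(A))$ consists of polynomials. It is stable under translations, hence under the derivations $\partial_i$.

Suppose that $y_1,\dots,y_{j-1}$ have been found, and put $R=F[x_1,\dots,x_{j-1}]$. Since $|A|$ defines a generically finite map, $V\not\subset R$. Choose $f\in V\setminus R$ of least degree, so that all $\partial_if$ lie in $R$. Taking $i\ge j$ shows that $f=\sum_{i\ge j}g_ix_i+p$ with $g_i,p\in R$. Taking $i<j$ then shows that the $g_i$ are constant. They are not all zero, and a linear change of $x_j,\dots,x_n$ puts $f$ in the required form.

We have $dx=dy_1\wedge\dots\wedge dy_n$. If $t$ is a local equation of $D_\alpha$, each $t^{\nu_\alpha}dy_j$ is a logarithmic form at the generic point of $D_\alpha$. Hence $2\le\rho_\alpha\le n\nu_\alpha+1$, and so $\nu_\alpha\ge1$. For an $\alpha$ with $\rho_\alpha=a\lambda_\alpha$ we get $\kappa\nu_\alpha\le(n+1)\nu_\alpha$. ∎

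Note that $y=(y_1,\dots,y_n)$ is an automorphism of $\mathbf A^n$ over $F$.

**Examples 1.6.** Since $aL+\omega_X$ is effective, a lower bound for the index of $(X,\omega_X^{-1})$ holds for every big $L$.

1. Let $X$ be the blow-up of $\mathbf P^n$ along a smooth proper subscheme of the hyperplane at infinity, with irreducible components $Z_i$. Let $D_0$ be the strict transform of that hyperplane and $D_i$ the exceptional divisors. The hyperplane class is $A=D_0+\sum D_i$, and the anticanonical class is $(n+1)D_0+\sum(\dim Z_i+2)D_i$ (see [5], §1). So the index is at least $2+\min\dim Z_i$, whatever the number and the degrees of the $Z_i$.

2. In the same situation, suppose that $L$ is ample and that no $Z_i$ is a linear subspace over $F$. Write $aL=hA-\sum e_iD_i$, where $h\ge n+1$ and $e_i>0$. A secant line of $Z_i$ not contained in it gives $2e_i\le h$. So the index is at least $(n+1)/2$, with no condition on $\dim Z_i$.

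3. Let a vector group act linearly on $\mathbf P^N$, and give one of its orbits the usual height. On an equivariant resolution of the closure, take $L=A=\mathcal O(1)$. The index is at least $a$. Thus Theorem 1 applies as soon as the rational points of the orbit grow with exponent $a>2d+3$.

## 2. Heights, logarithmic forms

### 2.1. Local heights

For a place $v$ of $F$, let $\mathbf C_v$ be the completion of an algebraic closure of $F_v$. Its absolute value $|\cdot|_v$ extends one of the usual absolute values of $\mathbf Q$. For families of functions indexed by $v$, the notation $f_v\preceq g_v$ means that $f_v\le c_vg_v$, with constants $c_v$ equal to $1$ for almost all $v$.

Choose adelic metrics on the $\mathcal O(D_\alpha)$, with canonical sections $\mathsf s_\alpha$. Put $h_{\alpha,v}=\|\mathsf s_\alpha\|_v^{-1}$ on $G(\mathbf C_v)$. Global sections have bounded norm, so
$$1\preceq h_{\alpha,v},\qquad \max(1,|y_j|_v)\preceq\prod_\alpha h_{\alpha,v}^{\nu_\alpha}.\tag{H1}$$

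Since $D_\alpha$ is $G$-stable, its pull-backs to $G\times X$ under the action and under the projection coincide. The same holds on a model, away from finitely many places. Therefore
$$h_{\alpha,v}(x+u)\preceq h_{\alpha,v}(x)\tag{H2}$$
when $u$ ranges over bounded subsets of $G(\mathbf C_v)$ which lie in the unit ball for almost all $v$. This is the invariance property used in [5] and [6].

### 2.2. Towers

The next construction is modelled on cell decomposition (cf. [7]), but we need it at all places simultaneously.

A *tower* is a sequence $P=(P_1,\dots,P_n)$ of non-zero polynomials $P_j\in F[x_1,\dots,x_j]$ with $x_j\mid P_j$. Let $U_P\subset\mathbf A^n$ be the open set where no $P_j$ vanishes. For $z\in\mathbf C_v^{j-1}$ with $P_j(z,\cdot)\ne0$, let $R_j(z)$ be the set of roots of $P_j(z,\cdot)$. For $x\in U_P(\mathbf C_v)$ put
$$\delta_{P,v}(x)=\prod_{j=1}^n\operatorname{dist}\big(x_j,R_j(x_1,\dots,x_{j-1})\big).$$

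Replacing the $P_j$ by multiples shrinks $U_P$ and can only decrease $\delta_{P,v}$. We call this *refining* the tower. Finitely many towers have a common refinement, and $U_P$ can be made to lie in any given dense open set.

For non-zero elements $f_1,\dots,f_n$ of a finite extension of $F(x_1,\dots,x_n)$, define $J(f)$ by
$$d\log f_1\wedge\dots\wedge d\log f_n=J(f)\,dx.$$

**Lemma 2.3.** *Let $W$ be a smooth projective variety with function field $F(x_1,\dots,x_n)$, and let $E$ be a strict normal crossings divisor on $W$. Endow $\omega_W(E)$ with an adelic metric. There are finitely many $n$-tuples $f^{(i)}$ of non-zero rational functions such that, on a dense open subset of $W$,*
$$\|dx\|_v^{-1}\preceq\max_i|J(f^{(i)})|_v .$$

*Proof.* At a closed point, choose local parameters $t_1,\dots,t_n$ such that $E$ is given by $t_1\cdots t_r=0$. For $f=(t_1,\dots,t_r,1+t_{r+1},\dots,1+t_n)$, the form $J(f)\,dx$ generates $\omega_W(E)$ near this point. We obtain a finite affine cover $(W_i)$ of $W$ with generators $J(f^{(i)})\,dx$.

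Since $W$ is projective, the sets $W(\mathbf C_v)$ are covered by adelically bounded subsets of the $W_i$ ([13], Ch. 10, §1). On the $i$th of these, $1\preceq\|J(f^{(i)})\,dx\|_v$. ∎

**Proposition 2.4.** *Let $k$ be a finite extension of $F(x_1,\dots,x_n)$ and let $f_1,\dots,f_n\in k^*$. There is a tower $P$ with the following properties. The normalization $U'$ of $U_P$ in $k$ is étale over $U_P$, the $f_i$ are units on $U'$, and*
$$|J(f)(x')|_v\preceq\delta_{P,v}(x)^{-1}$$
*for every $x'\in U'(\mathbf C_v)$ with image $x$.*

*Proof.* The first two properties can always be achieved by refining. We prove the inequality by induction on $n$, the case $n=0$ being trivial.

*Step 1: $k=F(x_1,\dots,x_n)$.* Over a finite extension $k_0$ of $F(x_1,\dots,x_{n-1})$ we can factor
$$f_i=a_i\prod_l(x_n-c_l)^{e_{il}},$$
with $a_i\in k_0^*$, distinct $c_l\in k_0$, and $e_{il}\in\mathbf Z$. For $c\ne c'$, the Steinberg relation gives
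$$d\log(x_n-c)\wedge d\log(x_n-c')=d\log(c'-c)\wedge\big(d\log(x_n-c')-d\log(x_n-c)\big).$$

Expand $\bigwedge d\log f_i$ and apply this identity repeatedly, as in Milnor's treatment of the $K$-theory of a rational function field [18]. We reach terms with at most one factor involving $x_n$. Terms with no such factor vanish, because $k_0$ has transcendence degree $n-1$. Hence $J(f)$ is a finite sum of terms
$$\pm\frac{J(f')}{x_n-c_l},\qquad f'\in(k_0^*)^{n-1}.$$

By induction, one tower $(P_1,\dots,P_{n-1})$ serves for all these $f'$. Refine it so that the $c_l$ are regular on the corresponding cover. Let $P_n$ be the product of $x_n$ and of the numerators and denominators of the $f_i$.

Given $x\in U_P(\mathbf C_v)$, lift $(x_1,\dots,x_{n-1})$ to that cover. The values of the $c_l$ at the lift belong to $R_n(x_1,\dots,x_{n-1})$. So each term is $\preceq\delta_{P,v}(x)^{-1}$ in absolute value, and so is the sum.

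*Step 2: the general case.* We may assume that $k$ is Galois over $F(x_1,\dots,x_n)$. Choose a dense affine open set $U\subset\mathbf A^n$ over which the cover is étale and the $f_i$ are units. Choose a smooth projective $W\supset U$ such that $E=W\setminus U$ has strict normal crossings. Let $\Phi_l$ be the $l$th elementary symmetric function of the conjugates of $J(f)$.

We claim that $\Phi_l\,(dx)^{\otimes l}$ is a regular section of $\omega_W(E)^{\otimes l}$. It suffices to check this at the generic point of each prime divisor of $W$. Let $J_0\,dx$ be a local generator of $\omega_W(E)$ there. Ramification is tame and occurs only over $E$. So $J_0\,dx$ also generates the logarithmic $n$-forms at every prime divisor of the normalization lying above the given one. The form $J(f)\,dx$ is logarithmic, and regular over $U$. Thus $J(f)/J_0$ is integral at all these primes, and $\Phi_l/J_0^l$ is regular. This proves the claim.

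It follows that $|\Phi_l|_v\preceq\|dx\|_v^{-l}$. The usual bound for the roots of a monic polynomial now gives
$$|J(f)|_v\preceq\max_l|\Phi_l|_v^{1/l}\preceq\|dx\|_v^{-1}.$$
We conclude by Lemma 2.3 and Step 1. ∎

**Corollary 2.5.** *There is a tower $P$ such that $\delta_{P,v}\preceq\prod_\alpha h_{\alpha,v}^{\rho_\alpha-1}$ on $U_P(\mathbf C_v)$.*

*Proof.* As a rational section of $\omega_X(D)$, the form $dx$ has divisor $-\sum(\rho_\alpha-1)D_\alpha$. So we may choose the metric with $\|dx\|_v=\prod h_{\alpha,v}^{\rho_\alpha-1}$. Apply Lemma 2.3 to $(X,D)$, and then Proposition 2.4. ∎

### 2.6. Discs of radius at least one

Some of the distances in $\delta_{P,v}$ may be very small, and then Corollary 2.5 says little about the others. A bounded translation removes this defect.

**Proposition 2.7.** *There are an integer $e$ and, for all $v$, $j$ and $z\in\mathbf C_v^{j-1}$, a non-empty set $Z_{j,v}(z)\subset\mathbf C_v$ with at most $e$ elements, such that the functions*
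$$r_{j,v}(x)=\max\big(1,\operatorname{dist}(x_j,Z_{j,v}(x_1,\dots,x_{j-1}))\big)$$
*satisfy, on all of $G(\mathbf C_v)$,*
$$\prod_{j=1}^nr_{j,v}\preceq\prod_\alpha h_{\alpha,v}^{\rho_\alpha-1},\qquad r_{j,v}\preceq\prod_\alpha h_{\alpha,v}^{\nu_\alpha}.$$

*Proof.* Take $P$ from Corollary 2.5. Refine $P_{n-1},\dots,P_1$ in turn so that $P_{j-1}$ is divisible by the leading coefficient of $P_j$ with respect to $x_j$. Let $N$ bound the degrees of the $P_j$.

For archimedean $v$, put $\Sigma_v=\{0,2,\dots,2N\}$. For finite $v$, let $\Sigma_v$ consist of $N+1$ integral elements of $\mathbf C_v$ with distinct residues. In both cases, an open disc of radius $1$ contains at most one point of any translate of $\Sigma_v$.

Let $Z_{j,v}(z)$ be the union of $\{-p_j(z)\}$ and of the sets
$$R_j\big(z+(u_1,\dots,u_{j-1})\big)-u_j,\qquad u\in\Sigma_v^j,$$
whenever these are defined. Its cardinality is bounded independently of $v$ and $z$. We have $r_{j,v}\le\max(1,|y_j|_v)$, so (H1) gives the second inequality.

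Given $x$, choose $u_1,\dots,u_n\in\Sigma_v$ successively so that $x_j+u_j$ is at distance at least $1$ from $R_j(x_1+u_1,\dots,x_{j-1}+u_{j-1})$. This set is defined, because the previous choice makes $P_{j-1}$ non-zero. It has at most $N$ elements, so a suitable $u_j$ exists.

Then $x+u\in U_P(\mathbf C_v)$, and $r_{j,v}(x)$ is at most the $j$th factor of $\delta_{P,v}(x+u)$. Corollary 2.5 and (H2) give the first inequality. ∎

## 3. The affine line

### 3.1. Normalizations

Let $K\in\mathcal K$. Put $g=[K:\mathbf Q]$, and let $\Delta_K$ be the absolute value of the discriminant of $K$. **From now on, implied constants and the letters $C$, $c$ depend only on $F,X,L,A,\kappa,d$, on the choices made above, and on $\varepsilon$ and $s$ when these occur. They never depend on $K$.**

For each place $w$ of $K$ above $v$, fix an embedding $K_w\to\mathbf C_v$ over $F_v$. Let $n_w$ be the local degree of $w$ over $\mathbf Q$, and put
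$$|\cdot|_w=|\cdot|_v^{n_w},\qquad h_{\alpha,w}=h_{\alpha,v}^{n_w},\qquad r_{j,w}=r_{j,v}^{n_w}.$$
The product formula holds for the $|\cdot|_w$. We write $\mathrm H_K(\eta_0:\dots:\eta_N)=\prod_w\max_i|\eta_i|_w$, and
$$M_K(x)=\mathrm H_K(1:y_1(x):\dots:y_n(x))\qquad(x\in G(K)).$$

The following is a form of Silverman's inequality [23].

**Lemma 3.2.** (i) *If $\eta_1,\dots,\eta_g$ is a basis of $K$ over $\mathbf Q$, then $\Delta_K^{1/2}\le g!\,\mathrm H_K(\eta_1:\dots:\eta_g)$.*

(ii) *If the monomials of degree at most $s$ in $y_1(x),\dots,y_n(x)$ span $K$ over $F$, then $\Delta_K\ll M_K(x)^{2s}$.*

*Proof.* Let $\mathfrak b$ be the fractional ideal generated by the $\eta_i$. The determinant of their complex embeddings has absolute value at least $N\mathfrak b\cdot\Delta_K^{1/2}$ and at most $g!\prod_{w\mid\infty}\max_i|\eta_i|_w$. The finite places contribute $N\mathfrak b^{-1}$ to the height, which gives (i).

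For (ii), apply (i) to a basis chosen among the products of the monomials with a fixed integral basis of $F$. ∎

The next estimate is applied to each coordinate. The way the successive minima are paired in its proof comes from [4]; see also [1] and [9].

**Proposition 3.3.** *Let $(r_w)$ be positive real numbers, almost all equal to $1$, with $r_w\in|K_w^*|_w$ for finite $w$. Suppose that $Q=\prod r_w\ge1$. Then*
$$\#\{\xi\in K\ ;\ |\xi|_w\le r_w\text{ for all }w\}\ll Q\,\min(Q,\Delta_K^{1/2})^{-1/2}.$$

*Proof.* The finite conditions define a lattice in $K\otimes\mathbf R$, and the infinite ones define a symmetric convex body. Let $t_1\le\dots\le t_g$ be the successive minima, attained at independent vectors $\xi_1,\dots,\xi_g$. Put $\mu_i=t_i^gQ$. By the product formula, $\mu_i\ge1$. The standard upper bound for lattice points shows that the number to be estimated is
$$\ll\prod_i\max(1,t_i^{-1})=Q\prod_i\min(\mu_i,Q)^{-1/g}.$$

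Suppose that $i+j=g+1$. The products $\xi_l\xi_{l'}$ with $l\le i$ and $l'\le j$ span $K$ over $\mathbf Q$. Otherwise two subspaces of dimensions $i$ and $j$ would be orthogonal for a non-degenerate form $\operatorname{Tr}(\beta\xi\xi')$, with $\beta\ne0$.

Lemma 3.2(i) therefore gives $\mu_i\mu_j\gg\Delta_K^{1/2}$. Since $\mu_i,\mu_j,Q\ge1$,
$$\min(\mu_i,Q)\min(\mu_j,Q)\ge\min(\mu_i\mu_j,Q)\gg\min(\Delta_K^{1/2},Q).$$
Multiply these inequalities over $i=1,\dots,g$. ∎

## 4. A uniform bound

### 4.1. Profiles

Fix a finite set $S$ of places of $F$, containing the archimedean ones, such that outside $S$:

- the constants in (H1) and Proposition 2.7 equal $1$;
- the fields $F_\alpha$ are unramified;
- $X$ has a smooth projective model, with an action of $\mathbf G_a^n$, in which $D$ has relative strict normal crossings and complement $\mathbf G_a^n$;
- all the metrics come from this model.

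Let $q_w$ be the size of the residue field if $w$ is finite, and put $q_w=2$ otherwise. The *profile* of $x\in G(K)$ is the finitely supported family $\mathbf m=(m_{\alpha,w})$ given by
$$m_{\alpha,w}=\max\big(0,\lfloor\log h_{\alpha,w}(x)/\log q_w\rfloor\big).$$
For $w\nmid S$ we have $h_{\alpha,w}(x)=q_w^{m_{\alpha,w}}$. For $w\mid S$ this holds up to bounded factors. The number of places $w\mid S$ is bounded, and so are their $q_w$.

Write $m_w=(m_{\alpha,w})_\alpha$ and $|m_w|=\sum_\alpha m_{\alpha,w}$. For a real vector $\mu=(\mu_\alpha)$ and a set $\Pi$ of places, put
$$\mathbf m_\Pi^\mu=\prod_{w\in\Pi}q_w^{\langle\mu,m_w\rangle}.$$
We omit $\Pi$ when it consists of all places. In exponents, $1$ denotes the vector $(1,\dots,1)$. Thus
$$H_K(x)\asymp\mathbf m^\lambda,\qquad M_K(x)\ll\mathbf m^\nu .$$

For $w\nmid S$, let $b_\alpha(w)$ be the number of primes of $K\otimes_FF_\alpha$ of residue degree one over $w$. It is also the number of geometric components of $D_\alpha$ modulo $w$ which are defined over the residue field. Let $1_\alpha$ be the $\alpha$th unit vector. With a large constant $C$, define
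$$\varphi_w(m)=\begin{cases}1&\text{if }m=0,\\ b_\alpha(w)+Cq_w^{-1/2}&\text{if }m=1_\alpha\text{ and }w\nmid S,\\ C|m|^n&\text{otherwise,}\end{cases}$$
and put $\varphi(\mathbf m)=\prod_w\varphi_w(m_w)$.

**Lemma 4.2.** *Let $w\nmid S$. The set of $x\in K_w^n$ with $h_{\alpha,w}(x)=q_w^{m_\alpha}$ for all $\alpha$ is a union of at most $\varphi_w(m)\,q_w^{\langle\rho-1,m\rangle}$ cosets of $\mathfrak o_w^n$. If it is non-empty, then $\varphi_w(m)\ge1$.*

*Proof.* The set is invariant under $\mathfrak o_w^n$, so the number of cosets is its volume. We compute this as in [8].

Put $q=q_w$ and $I=\{\alpha\ ;\ m_\alpha>0\}$. Let $D_I^\circ$ be the locus of points lying on exactly the $D_\alpha$ with $\alpha\in I$. On the residue disc of a point of $D_I^\circ(\mathbf F_q)$, equations of these $D_\alpha$ form part of a system of coordinates $t$, and $|dx|_w=\prod h_{\alpha,w}^{\rho_\alpha}|dt|_w$. The volume is therefore
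$$q^{\langle\rho-1,m\rangle}\,(q-1)^{|I|}q^{-n}\,\#D_I^\circ(\mathbf F_q).$$
This equals $1$ if $m=0$. In general $\#D_I^\circ(\mathbf F_q)\ll q^{n-|I|}$, and the Lang–Weil estimate gives
$$\#D_\alpha(\mathbf F_q)\le b_\alpha(w)q^{n-1}+O(q^{n-3/2}).$$
Finally, $D_\alpha$ has smooth reduction, so it has no $\mathbf F_q$-point if $b_\alpha(w)=0$. ∎

Put $\sigma=(\rho+a\lambda)/2$. Then $\rho_\alpha\le\sigma_\alpha\le a\lambda_\alpha$, and $\sigma_\alpha=a\lambda_\alpha$ exactly when $\rho_\alpha=a\lambda_\alpha$.

**Proposition 4.3.** *Let $1\le T\le\Delta_K^{1/2}$. The number of $x\in G(K)$ with profile $\mathbf m$ and $M_K(x)\ge T$ is*
$$\ll T^{-(\kappa-1)/2+\varepsilon}\,\varphi(\mathbf m)\,\mathbf m^{\sigma-1}.$$

*Proof.* We may assume that such a point exists. Then $\mathbf m^\nu\ge cT$, and $\varphi_w(m_w)\ge1$ for all $w$.

*Step 1: choice of places.* Proposition 2.7 costs a constant factor at each place where it is used. To keep the correct power of $\log B$, we use it at few places.

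Let $\Pi$ be minimal among the sets of places which contain those above $S$ and satisfy $\mathbf m_\Pi^\nu\ge cT$. Each $w\in\Pi$ not above $S$ contributes at least $q_w$ to $\mathbf m_\Pi^\nu$, since $\nu_\alpha\ge1$. By minimality, the product of all but one of these $q_w$ is $O(T)$. At most $g$ places lie over a given prime, so for every fixed $C$,
$$C^{|\Pi|}\ll T^\varepsilon .$$

*Step 2: local data.* For $w\notin\Pi$, fix the class of $x$ modulo $\mathfrak o_w^n$. By Lemma 4.2 there are at most $\varphi_w(m_w)q_w^{\langle\sigma-1,m_w\rangle}$ choices.

For $w\in\Pi$, fix the non-negative integers
$$l_{j,w}=\lfloor\log r_{j,w}(x)/\log q_w\rfloor\qquad(1\le j\le n).$$
By Proposition 2.7 there are $\ll(1+|m_w|)^n\ll\varphi_w(m_w)$ choices at $w$.

Altogether, the number of choices of local data is
$$\ll T^\varepsilon\,\varphi(\mathbf m)\,\mathbf m^{\sigma-1}/\mathbf m_\Pi^{\sigma-1}.$$
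It remains to show that each choice accounts for $\ll T^{-(\kappa-1)/2+\varepsilon}\,\mathbf m_\Pi^{\sigma-1}$ points.

Put $Q_j=\prod_{w\in\Pi}q_w^{l_{j,w}}$ and $M=C\mathbf m_\Pi^\nu$. If $C$ is large enough, then $M\ge2T$, and Proposition 2.7 gives
$$1\le Q_j\le M,\qquad\prod_jQ_j\ll\mathbf m_\Pi^{\rho-1}.$$
Only the places above $S$ contribute to the constants here.

*Step 3: one coordinate.* Fix $x_1,\dots,x_{j-1}$. For each $w\in\Pi$, fix also an element $z_w$ of $Z_{j,v}(x_1,\dots,x_{j-1})$ nearest to $x_j$. This involves at most $e^{|\Pi|}$ choices, and then $|x_j-z_w|_w<q_w^{l_{j,w}+1}$.

The difference $\xi\in K$ of two remaining values of $x_j$ satisfies:

- $|\xi|_w\le1$ for $w\notin\Pi$;
- $|\xi|_w\le q_w^{l_{j,w}}$ for finite $w\in\Pi$, because $|\xi|_w$ is zero or a power of $q_w$;
- $|\xi|_w\le8q_w^{l_{j,w}}$ for infinite $w$.

By Proposition 3.3, there are $\ll Q_j\min(Q_j,T)^{-1/2}$ such values.

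*Step 4: all coordinates.* Define $\theta\in[0,1)$ by $M^\theta=T$. Since $1\le Q_j\le M$, we have $\min(Q_j,T)\ge Q_j^\theta$. Put
$$R=\mathbf m_\Pi^{\rho-1},\qquad R'=\mathbf m_\Pi^{a\lambda-1}\ge R.$$
The number of points with the given local data is
$$\ll e^{n|\Pi|}\prod_jQ_j^{1-\theta/2}\ll T^\varepsilon R^{1-\theta/2}\le T^\varepsilon(RR')^{1/2}R'^{-\theta/2}.$$

Here $(RR')^{1/2}=\mathbf m_\Pi^{\sigma-1}$. The hypothesis on the index gives $a\lambda_\alpha-1\ge(\kappa-1)\nu_\alpha$. Hence $R'\gg M^{\kappa-1}$, and $R'^{-\theta/2}\ll T^{-(\kappa-1)/2}$. ∎

**Lemma 4.4.** *For $B\ge1$,*
$$\sum_{\mathbf m^\lambda\le B}\varphi(\mathbf m)\,\mathbf m^{\sigma-1}\ll\Delta_K^\varepsilon\,B^a(\log2B)^{b(K)-1},$$
*where $\mathbf m$ runs over all finitely supported families of non-negative integers.*

*Proof.* Let $(K_i)$ be the list of all field factors of all the $K\otimes_FF_\alpha$. Put $\lambda_i=\lambda_\alpha$ and $\sigma_i=\sigma_\alpha$ when $K_i$ comes from $F_\alpha$.

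The number of ideals of $K_i$ of norm at most $t$ is $\ll\Delta_K^\varepsilon t$, uniformly for $t\ge1$. Indeed, for $t$ below a fixed power of $\Delta_K$ this follows from the divisor bound. For larger $t$ it follows from the ideal theorem: the residue of $\zeta_{K_i}$ is $\ll\Delta_K^\varepsilon$, and the error term saves a power of $t$ and is polynomial in $\Delta_K$.

Exactly $b(K)$ indices satisfy $\sigma_i=a\lambda_i$, and the others satisfy $\sigma_i<a\lambda_i$. A dyadic decomposition therefore gives
$$\sum_{\prod N\mathfrak a_i^{\lambda_i}\le B}\ \prod_iN\mathfrak a_i^{\sigma_i-1}\ll\Delta_K^\varepsilon\,B^a(\log2B)^{b(K)-1},\tag{$*$}$$
where $\mathfrak a_i$ runs over the non-zero integral ideals of $K_i$.

To a tuple $(\mathfrak a_i)$ attach the family $m_{\alpha,w}=\sum_i\operatorname{ord}_wN_{K_i/K}\mathfrak a_i$, the sum being over the $K_i$ which come from $F_\alpha$. At infinite places put $m_{\alpha,w}=0$. Let $\psi(\mathbf m)$ be the number of tuples with family $\mathbf m$. The left side of $(*)$ is then $\sum_{\mathbf m^\lambda\le B}\psi(\mathbf m)\mathbf m^{\sigma-1}$. The function $\psi$ is a product of local factors, with $\psi_w(0)=1$ and $\psi_w(1_\alpha)=b_\alpha(w)$ for $w\nmid S$.

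Define $\chi$ in the same way as $\varphi$, but without the terms $b_\alpha(w)$. Checking place by place, we find
$$\varphi(\mathbf m)\le\sum_{\mathbf m'+\mathbf m''=\mathbf m}\psi(\mathbf m')\chi(\mathbf m'').$$
Apply $(*)$ to the sum over $\mathbf m'$, with $B/(\mathbf m'')^\lambda$ in place of $B$. Since $\sigma\le a\lambda$, it remains to bound $\sum\chi(\mathbf m)\mathbf m^{-1}$. This is an Euler product. Its factors are $O(1)$ for $w\mid S$ and $1+O(q_w^{-3/2})$ elsewhere, so it is bounded uniformly in $K$. ∎

Summing Proposition 4.3 over the profiles with $\mathbf m^\lambda\ll B$ gives the main estimate.

**Theorem 4.5.** *Suppose that $(X,L)$ has index at least $\kappa\ge1$. Uniformly for $K\in\mathcal K$, $1\le T\le\Delta_K^{1/2}$ and $B\ge1$,*
$$\#\{x\in G(K)\ ;\ H_K(x)\le B,\ M_K(x)\ge T\}\ll\Delta_K^\varepsilon\,T^{-(\kappa-1)/2}\,B^a(\log2B)^{b(K)-1}.$$

## 5. Summation over fields

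We use two bounds of the form
$$\#\{K\in\mathcal K\ ;\ \Delta_K\le t\}\ll t^\gamma .$$
By Schmidt [21], one may take $\gamma=(d+2)/4$. By Lemke Oliver and Thorne [15], one may take $\gamma=C_1\log^2g$ with $C_1$ absolute.

### 5.1. Proof of Theorem 1

As in Widmer's work [24], we measure a field both by its discriminant and by the height of its smallest generator. Let $\tau_K$ be the least value of $M_K(x)$ for $x\in G(K)$ with $F(x)=K$, and put
$$T_K=\min(\tau_K,\Delta_K^{1/2}).$$

Take $x$ attaining $\tau_K$. The $y_j(x)$ generate $K$, so some $\xi=\sum c_jy_j(x)$ with integers $0\le c_j\le d^2$ generates $K$. The minimal polynomial of $\xi$ defines a point of $\mathbf P^d(F)$ of height $\ll\tau_K$. By Schanuel's theorem [19], there are $\ll t^{d+1}$ fields with $\tau_K\le t$. Together with Schmidt's bound, this gives
$$\#\{K\in\mathcal K\ ;\ T_K\le t\}\ll t^{d+1}+t^{(d+2)/2}\ll t^{d+1}.$$

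The powers $1,\xi,\dots,\xi^{d-1}$ span $K$ over $F$, so Lemma 3.2(ii) applies with $s=d-1$. Hence $\Delta_K\ll T_K^{2d}$. As $(\kappa-1)/2>d+1$, we conclude that for small $\varepsilon$,
$$\sum_{K\in\mathcal K}\Delta_K^\varepsilon\,T_K^{-(\kappa-1)/2}<\infty .$$

Let $N_K^*(B)$ be the number of $x\in G(K)$ with $F(x)=K$ and $H_K(x)\le B$. Then $N_d(G,L,B)=\sum_KN_K^*(B)$. For $B\ge2$, Theorem 4.5 with $T=T_K$ gives
$$\frac{N_K^*(B)}{B^a(\log B)^{b_d-1}}\ll\Delta_K^\varepsilon\,T_K^{-(\kappa-1)/2}.$$

Now fix $K$. A point with $H_K(x)\le B$ which is defined over a proper intermediate field $K'$ has $H_{K'}(x)\le B^{1/2}$. By Theorem 1.3, such points are negligible. So the quotient above tends to $c(K)$ if $b(K)=b_d$, and to $0$ otherwise. The theorem follows by dominated convergence. ∎

### 5.2. Proof of Theorem 2

We first choose an integer $s\ge1$ and an admissible exponent $\gamma\ge1$ such that
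$$\kappa>1+4s\gamma,\qquad\binom{n+s}{s}\ge d.$$
Recall that $n\ge\kappa-1$ by Lemma 1.5. If $\kappa>d+3$, take $s=1$ and $\gamma=(d+2)/4$. In the other case, take $s=\lceil\log_2d\rceil$ and $\gamma=\max(1,C_1\log^2g)$. For a suitable $C_0$ the first inequality holds. Then $n\ge s$, and the binomial coefficient is at least $2^s\ge d$. In both cases $n\ge3$.

*The invariants of $Y$.* The map $X^d\to Y$ is étale in codimension one. It identifies $\operatorname{Pic}(Y)_{\mathbf R}$ with $\operatorname{Pic}(X^d)_{\mathbf R}^{S_d}=\operatorname{Pic}(X)_{\mathbf R}$, compatibly with effective cones and canonical classes.

A non-trivial permutation has age at least $n/2>1$ at each of its fixed points. So $Y$ is terminal by the Reid–Tai criterion, and its invariants may be computed without passing to a resolution. They are therefore $a$ and $b(F)$.

The metrized bundle $L^{\boxtimes d}$ descends to $Y$. If $x$ has degree $d$, the cycle $[x]\in Y(F)$ of its conjugates has height $H_{F(x)}(x)$.

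*The thin set.* Let $F'$ be a finite Galois extension of $F$ containing the $F_\alpha$. Let $\mathcal K'\subset\mathcal K$ be the non-empty set of fields linearly disjoint from $F'$. For $K\in\mathcal K'$ we have $b(K)=b(F)$.

By Lemma 3.2(ii), there is $c_1\in(0,1]$ such that
$$M_K(x)\ge c_1\Delta_K^{1/(2s)}\tag{$**$}$$
whenever the monomials of degree at most $s$ in $y(x)$ span $K$. Let $Z$ be the complement in $Y(F)$ of the set of cycles $[x]$ for which $x\in G(\bar F)$, $K=F(x)\in\mathcal K'$, and $(**)$ holds.

A cycle in $Z$ is of at least one of the following kinds.

1. It meets $D$, or it is not reduced.
2. Its $d$ points fail to impose independent conditions on the polynomials of degree at most $s$ in $y$.
3. It is reducible over $F'$.

Cycles of the first two kinds lie in a proper closed subset of $Y$, because $\binom{n+s}{s}\ge d$. Those of the third kind lift, over $F'$, to one of the covers $\operatorname{Sym}^iX\times\operatorname{Sym}^{d-i}X\to Y$ with $0<i<d$. They lie in a thin subset of $Y(F')$, whose intersection with $Y(F)$ is thin ([22], Proposition 3.2.1). Thus $Z$ is thin.

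*The count.* Apply Theorem 4.5 with $T=\max(1,c_1\Delta_K^{1/(2s)})$. The points $x$ which generate a given $K\in\mathcal K'$ and satisfy $(**)$ and $H_K(x)\le B$ number
$$\ll\Delta_K^{\varepsilon-(\kappa-1)/(4s)}\,B^a(\log2B)^{b(F)-1}.$$
These bounds are summable over $K$, since $(\kappa-1)/(4s)>\gamma$.

For fixed $K$, condition $(**)$ excludes only finitely many points, by Northcott's theorem. Each cycle comes from exactly $d$ points $x$. Dominated convergence now gives the theorem, with
$$c=\frac1d\sum_{K\in\mathcal K'}c(K).\qquad∎$$

**Remarks 5.3.**

1°) Some hypothesis on the index is necessary in Theorem 1. A line in $\mathbf P^n$ contains $\gg B^{d+1}$ points of degree $d$ and height at most $B$, by [17]. This exceeds $B^a=B^{n+1}$ when $n<d$.

2°) The proof of Theorem 1 applies to any non-empty subfamily of $\mathcal K$. For example, if the boundary components are geometrically irreducible, every Galois group which occurs in degree $d$ over $F$ accounts for a positive proportion of the points.

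3°) The method gives no error term. It also leaves open the compactifications of small index, and in particular it does not cover surfaces.
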